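\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ho}{\hat\omega}
\newcommand{\Pr}{}
\renewcommand{\Pr}{\Phi_{\rm rad}}
\newcommand{\Pf}{\Phi_{\rm fin}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}

\title{On a Class of Global Solutions to the 3D Relativistic and Classical Euler Equations near a Non-Vacuum Constant State}
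\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study irrotational solutions of the relativistic Euler equations in Minkowski spacetime, and of the classical compressible Euler equations, near a constant state of positive density. Small compactly supported disturbances of such a state are known to produce shocks. We prove that small disturbances which decay like $1/|x|$ and satisfy an explicit expansion condition launch smooth solutions on all of $\R^{1+3}$. These data form an open set in the irrotational class. No symmetry is assumed, and the equation of state only has to be genuinely nonlinear. At late times the sound wave converges to a rarefaction fan whose width grows linearly in $\log t$. The result follows from a global existence theorem for quasilinear wave equations that violate the null condition in every direction.
\end{abstract}

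\tableofcontents

\section{Introduction}

We consider a barotropic perfect fluid that fills $\R^3$, with density $\rho$ and pressure $p=p(\rho)$. Two models are treated together. The first is the relativistic Euler system for the Minkowski metric $m=\mathrm{diag}(-1,1,1,1)$,
\begin{equation}\label{eq:RE}
\begin{gathered}
u^\mu\p_\mu\rho+(\rho+p)\p_\mu u^\mu=0,\qquad m_{\mu\nu}u^\mu u^\nu=-1,\\
(\rho+p)u^\mu\p_\mu u^\alpha+(m^{\alpha\mu}+u^\alpha u^\mu)\p_\mu p=0 .
\end{gathered}
\end{equation}
The second is the classical system
\begin{equation}\label{eq:CE}
\p_t\rho+\nabla\cdot(\rho u)=0,\qquad \rho(\p_t u+u\cdot\nabla u)+\nabla p=0 .
\end{equation}
Repeated indices are summed. Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$.

Fix a density $\bar\rho>0$ near which $p$ is smooth. Write $c_s^2=p'(\rho)$, and assume $c^2:=p'(\bar\rho)>0$. For \eqref{eq:RE} we set
\[
\varpi=\bar\rho+p(\bar\rho),\qquad
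\Gamma=1-c^2+\frac{\varpi p''(\bar\rho)}{2c^2},\qquad
\mathfrak h(\rho)=\exp\int_{\bar\rho}^{\rho}\frac{p'(s)\,ds}{s+p(s)},\qquad w^i=\mathfrak h(\rho)u^i,
\]
and we assume $\varpi>0$ and $c\le1$. For \eqref{eq:CE} we set
\[
\varpi=\bar\rho,\qquad \Gamma=1+\frac{\varpi p''(\bar\rho)}{2c^2},\qquad w=u .
\]
Data are called \emph{irrotational} if $\nabla\times w=0$. The equation of state is \emph{genuinely nonlinear} if $\Gamma\ne0$. We have $\Gamma>0$ for the polytropic laws $p=\rho^{1+\kappa}$, $\kappa>0$, and for the linear laws $p=K\rho$, $0<K<1$.

\subsection{History and Background}

In one space dimension, Lax \cite{Lax} showed that compression produces singularities, whereas rarefaction does not. In three dimensions sound waves disperse, but too slowly to prevent breakdown. John \cite{John81} proved that every nontrivial compactly supported solution of certain quasilinear wave equations breaks down, and Sideris \cite{Sid85} proved breakdown for a class of small disturbances of a gas at rest. John \cite{John87} and H\"ormander \cite{Hor} bounded the lifespan of small solutions from below in terms of the radiation field of the data. Alinhac \cite{Ali99} showed that this bound is generically attained. Christodoulou \cite{Chr07} gave a full description of shock formation for \eqref{eq:RE}, and Christodoulou--Miao \cite{CM} did the same for \eqref{eq:CE}. See \cite{HKSW} for a survey.

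Small solutions of wave equations are global under the null condition \cite{Chr86,Kla86}, and for some equations under a weak form of it \cite{Ali03,Lin08}. Neither condition holds for a genuinely nonlinear fluid.

A different route to global solutions is expansion. Serre \cite{Serre} and Grassin \cite{Gra} obtained global solutions of \eqref{eq:CE} with small density and an expanding velocity field. For a gas surrounded by vacuum, Sideris \cite{Sid17} studied expanding affine motions, whose stability was proved by Had\v zi\'c--Jang \cite{HJ} and Shkoller--Sideris \cite{SS}. Recently Disconzi--Hu--Luo \cite{DHL} constructed an open class of spherically symmetric expanding solutions of \eqref{eq:RE} with a physical vacuum boundary. Expansion of the spacetime has a similar effect \cite{Speck,FOW}. In all of these works the density tends to zero as $t\to\infty$.

Much less is known when the density stays bounded below. Two works are closest to ours. Yu \cite{Yu} constructed future-global irrotational solutions of \eqref{eq:CE} by prescribing suitably signed asymptotic data and solving backward from infinity. That construction does not address stability under changes of the Cauchy data. Abbrescia--Speck--Yu \cite{ASY} proved a stable global existence theorem, on the entire spacetime, for small \emph{spherically symmetric} solutions of \eqref{eq:CE} with positive density. To our knowledge, the existence of an open set of global solutions near a constant state has remained open without symmetry, for both \eqref{eq:RE} and \eqref{eq:CE}. We settle this question in the irrotational class.

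\begin{thm}[Main Theorem: a Rough Version]\label{thm:rough}
Suppose $\Gamma>0$. Consider small irrotational data for \eqref{eq:RE} or \eqref{eq:CE}, given to leading order by $(\rho,w)=(\bar\rho+\eps\dot\rho,\eps\dot w)$. Assume that $\dot\rho$ has an admissible tail of size $1/|x|$, and that
\begin{equation}\label{eq:expansion}
\int_{x\cdot\omega=q}(\omega\cdot\nabla)^2\Big(\frac{c}{\varpi}\dot\rho+\omega\cdot\dot w\Big)\,dS<0
\qquad\text{for all }(q,\omega)\in\R\times\Sph .
\end{equation}
Then for small $\eps>0$ the solution is smooth on all of $\R^{1+3}$, and the same is true for all nearby irrotational data. As $t\to\infty$, the function $|x|(\rho-\bar\rho)$ converges to a rarefaction fan in the variable $(|x|-ct)/\log t$.
\end{thm}

The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor:euler}.

\begin{rmk}
\begin{enumerate}
\item The simplest example is a gas at rest whose excess density is a suitable hump with a $1/|x|$ tail. More generally, any smooth localized irrotational disturbance satisfies \eqref{eq:expansion} after a large enough multiple of such a hump is added. If $\Gamma<0$, the theorem holds with $\eps$ replaced by $-\eps$.
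\item The integral in \eqref{eq:expansion} is the quantity that determines the John--H\"ormander lifespan. For nontrivial compactly supported data it takes both signs. The slow decay of $\dot\rho$ is what makes \eqref{eq:expansion} possible; see Lemma \ref{lem:radiation}.
\item Our data have infinite excess mass. We do not treat vorticity or the borderline case of \eqref{eq:expansion}, and we do not claim that our class contains the data of \cite{ASY}.
\end{enumerate}
\end{rmk}

\subsection{Main Difficulties and Methodology}

\begin{enumerate}
\item \textbf{No dilution.} In \cite{HJ,DHL} the sound speed decays, so the nonlinear terms carry an integrable factor. Here the sound speed tends to $c>0$, and the nonlinear terms decay only like $1/t$.

\item \textbf{No exact background.} There is no explicit expanding solution to perturb. The approximate one that we use has infinite energy and produces a source term that is not integrable in time.

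\item \textbf{A sign has to survive for all time.} The quantity that measures rarefaction decays both in space and in time. A small negative value anywhere would eventually grow without bound, so every error must be compared with this quantity at the correct rate.

\item \textbf{Lack of symmetry.} Angular derivatives enter the equations along characteristics with a loss of regularity. The energy estimates that recover this loss close only if certain pointwise bounds hold with no growth at all, not even logarithmic growth.
\end{enumerate}

\subsubsection{Methodology}

Our argument resembles the strategy of \cite{DHL}. There one imposes an expanding ansatz that does not solve the equations, passes to Lagrangian coordinates, and integrates an ODE for the product of the density and the Jacobian of the flow. The expansion then controls the nonlinear terms. Here we follow the family of outgoing sound waves instead of the fluid particles.

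The following formal picture explains why this can work. Let $\phi$ be the velocity potential, normalize $c=1$, and put $q=r-t$. Near the sound cone, $X=\p_q(r\phi)$ approximately solves Burgers' equation
\[
\p_sX+\tfrac G2X\p_qX=0,\qquad s=\log t,
\]
where $G$ is a multiple of $\Gamma$. If $y=\p_qX$ is positive, the characteristics separate linearly in $s$. The function $y$ plays the role of a density: its product with the Jacobian $\mu$ of the characteristic flow is constant. Thus the linear expansion of \cite{DHL} reappears in the slow time $\log t$.

For the true equations we write $\mu y=y_0\calG$, where $y_0$ is the initial value and $\calG$ is a corrector. The pair $(\mu,\calG)$ solves a linear ODE along each characteristic. The tail of the data is chosen to decay more slowly than any finite-energy error, and this keeps $\calG$ close to $1$. Hence $y>0$ for all time. Positivity of $y$ is then a damping term in the equations for the first commuted derivatives of $\phi$, and it yields the bounds without growth that the energy method needs.

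Several tools are classical. The asymptotic equation is due to H\"ormander \cite{Hor}. The linearization of a Riccati equation by the Jacobian underlies the work on shock formation \cite{Lax,John87,Chr07}. The idea that a favorable sign at infinity is compatible with global existence is in \cite{Yu}. The combination of transport estimates with energies that grow like $t^{C\eps}$ follows Alinhac \cite{Ali03} and Lindblad \cite{Lin08}.

\subsection{Organization of the Paper}
\begin{itemize}
\item In Section \ref{sec:form} we reduce both Euler systems to a wave equation and define the expanding backgrounds.
\item Sections \ref{sec:setup} and \ref{sec:blocks} contain the functional setup and the identities used later.
\item In Section \ref{sec:boot} we state the bootstrap assumption and introduce the acoustic flow.
\item In Section \ref{sec:lag1} we prove that this flow expands. In Section \ref{sec:lag2} we deduce pointwise decay.
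\item Section \ref{sec:energy} contains the energy estimate, and Section \ref{sec:local} the local theory.
\item In Section \ref{sec:global} we state and prove the main theorem.
\end{itemize}

\subsection{List of Notations}
\begin{itemize}
\item $r=|x|$, $\omega=x/r$, $q=r-t$, $\tau=1+t+r$, $\jb q=(1+q^2)^{1/2}$, and $\ho=(-1,\omega)$.
\item $\p=(\p_t,\nabla)$ and $\Box=-\p_t^2+\Delta$. The Laplacian on $\Sph$ is $\Delta_\omega$.
\item $\p_\tau=\frac12(\p_t+\p_r)$ and $\p_q=\frac12(\p_r-\p_t)$ are the coordinate derivatives for $(\tau,q,\omega)$.
\item $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Unless we say otherwise, $C$ may depend on the equation and the background, but not on $T_0,\delta,\eps$ or the bootstrap time.
\end{itemize}

\section{A Potential Formulation around an Expanding Background}\label{sec:form}

\subsection{Reduction to a Wave Equation}

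For \eqref{eq:RE} we look for $\phi$ with $\mathfrak h(\rho)u_\alpha=\p_\alpha(\phi-t)$. This determines $(\rho,u)$ as smooth functions of $\p\phi$ near $\p\phi=0$. The one-form $\mathfrak hu$ is closed, and contracting its exterior derivative with $u$ gives the momentum equation. Since $d\mathfrak h/\mathfrak h=c_s^2\,d\rho/(\rho+p)$, the equation for $\rho$ is equivalent to
\[
\big(m^{\alpha\beta}+(1-c_s^{-2})u^\alpha u^\beta\big)\p_\alpha\p_\beta\phi=0 .
\]
For \eqref{eq:CE} we set $u=\nabla\phi$ and define $\rho$ by $\p_t\phi+\frac12|u|^2+\int_{\bar\rho}^\rho p'(s)s^{-1}ds=0$. The system then reduces to
\[
c^{-2}\big(c_s^2\Delta\phi-\p_t^2\phi-2u\cdot\nabla\p_t\phi-u^iu^j\p_i\p_j\phi\big)=0 .
\]
In both cases
\begin{equation}\label{eq:dictionary}
\nabla\phi=w,\qquad \p_t\phi=-\frac{c^2}{\varpi}(\rho-\bar\rho)+Q(\rho-\bar\rho,w),
\end{equation}
where $Q$ is smooth and vanishes to second order at the origin.

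We take $ct$ as the new time variable and call it $t$ again. Both equations now have the form
\begin{equation}\label{eq:wave}
\Box_g\phi:=\big(m^{\alpha\beta}+h^{\alpha\beta}(\p\phi)\big)\p_\alpha\p_\beta\phi=0,\qquad
h^{\alpha\beta}(\xi)=h^{\alpha\beta\gamma}\xi_\gamma+O(|\xi|^2),
\end{equation}
with $h^{\alpha\beta}=h^{\beta\alpha}$ smooth near $0$. For any equation of this form, define
\[
G(\omega)=h^{\alpha\beta\gamma}\ho_\alpha\ho_\beta\ho_\gamma .
\]
The null condition is $G\equiv0$.

To compute $G$ for the Euler equations, vary $\p\phi$ in the direction $\ho$, which is the covector $(-c,\omega)$ in the original variables. To first order, $u^i$ changes by $\omega^i$, $u^0$ is unchanged, $\rho$ changes by $\varpi/c$, and $c_s^2$ changes by $\varpi p''(\bar\rho)/c$. Substituting into the two equations gives, in both cases,
\begin{equation}\label{eq:G}
G=2\Gamma/c .
\end{equation}

From now on we study a general equation \eqref{eq:wave} with
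\begin{equation}\label{eq:Gpos}
G(\omega)>0\qquad\text{for all }\omega\in\Sph .
\end{equation}
The case $G<0$ reduces to this one by $\phi\mapsto-\phi$. John's equation $\Box\phi=\p_t\phi\,\p_t^2\phi$ is another example.

\subsection{Admissible Profiles and Expanding Data}

For a function $v$ on $\R^3$ let
\[
\|v\|_{\calH^k}=\sum_{|\alpha|\le k}\|\jb x^{|\alpha|}\nabla^\alpha v\|_{L^2}.
\]
Sobolev's inequality on dyadic annuli gives
\begin{equation}\label{eq:sob}
|\nabla^\alpha v|\lesssim\jb x^{-|\alpha|-3/2}\|v\|_{\calH^{|\alpha|+2}} .
\end{equation}

\begin{defn}\label{def:profile}
A smooth even function $f$ on $\R$ is an admissible profile if, for some $a\in(0,\frac12)$,
\[
f(q)\approx\jb q^{-1-a},\qquad |f^{(k)}(q)|\le C_k\jb q^{-1-a-k}\quad(k\ge1).
\]
Its mass and its tail are $A=\int_\R f$ and $\theta(x)=r^{-1}\int_{-r}^rf$.
\end{defn}

An example is $f=\jb q^{-5/4}$. Note that $r\theta\to A$ as $r\to\infty$.

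\begin{defn}\label{def:expanding}
Smooth data $(\Phi_0,\Phi_1)$ are expanding, with admissible profile $f$, if
\[
\|(\Phi_1+\theta,\nabla\Phi_0)\|_{\calH^{11}}<\infty
\]
and if, for all $(q,\omega)\in\R\times\Sph$,
\begin{equation}\label{eq:Y}
Y(q,\omega):=\frac1{4\pi}\int_{x\cdot\omega=q}(\omega\cdot\nabla)^2\big(\Phi_1-\omega\cdot\nabla\Phi_0\big)\,dS>0 .
\end{equation}
\end{defn}

The integrand is $O(\jb x^{-3})$ by \eqref{eq:sob}, so the integral converges. We will see that $(0,-\theta)$ has $Y=f$, and is therefore expanding.

\subsection{Equation for the Perturbation}

Fix expanding data. Let $F$ be given by $F(0)=0$ and $F'(q)=\int_{-\infty}^qf$, and set
\begin{equation}\label{eq:rad}
\Pr=\frac{F(r-t)-F(-r-t)}{r}=\frac1{2\pi}\int_{\Sph}F'(x\cdot\omega'-t)\,d\omega' .
\end{equation}
This is a smooth radial solution of $\Box\Pr=0$ with data $(A,-\theta)$. Let $\Pf$ solve $\Box\Pf=0$ with data $(\Phi_0,\Phi_1+\theta)$. Our background is $\Phi=\Pr+\Pf$. Additive constants play no role in \eqref{eq:wave}, and we will change them freely.

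We write $\phi=\eps\Phi+\Theta$. Then \eqref{eq:wave} becomes
\begin{equation}\label{eq:Theta}
\boxed{\ \Box_g\Theta=-\eps\,h^{\alpha\beta}(\p\phi)\,\p_\alpha\p_\beta\Phi .\ }
\end{equation}
Here and below, the coefficients of $\Box_g$ are always evaluated at $\p\phi$.

\section{Functional Setup}\label{sec:setup}

We work in $t\ge0$. Let $Z$ denote any of Klainerman's vector fields \cite{Kla85},
\[
\p_\alpha,\qquad x^i\p_j-x^j\p_i,\qquad t\p_i+x^i\p_t,\qquad t\p_t+r\p_r ,
\]
and let $Z^I$ denote a product of $|I|$ of them. Define
\[
|\psi|_k=\sum_{|I|\le k}|Z^I\psi|,\qquad
\calE_k[\psi](t)=\sum_{|I|\le k}\|\p Z^I\psi(t)\|_{L^2(\R^3)},\qquad \calE_k=\calE_k[\Theta].
\]
We use the following standard facts; see \cite[Chapter 6]{Hor} or \cite[Chapters I--II]{Sogge}. The commutator $[\Box,Z]$ is a constant multiple of $\Box$, and $[\p_\alpha,Z]$ is a combination of the $\p_\beta$ with constant coefficients. Moreover,
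\begin{align}
\jb q|\p\psi|&\lesssim|\psi|_1,\label{eq:qgain}\\
\tau\jb q^{1/2}|\psi(t,x)|&\lesssim\sum_{|I|\le2}\|Z^I\psi(t)\|_{L^2},\label{eq:KS}
\end{align}
and, when the coefficients $h^{\alpha\beta}$ are small,
\begin{equation}\label{eq:energy}
\|\p\psi(t)\|_{L^2}\lesssim\|\p\psi(0)\|_{L^2}+\int_0^t\big(\|\Box_g\psi\|_{L^2}+\|\p h\|_{L^\infty}\|\p\psi\|_{L^2}\big)\,ds .
\end{equation}

\begin{lem}\label{lem:KS}
Suppose $\calE_{k+2}[\psi](t)\le B(t)$, with $B$ locally bounded. After subtracting a constant from $\psi$,
\[
|\p\psi|_k\lesssim B\tau^{-1}\jb q^{-1/2},\qquad|\psi|_k\lesssim B\tau^{-1/2}.
\]
\end{lem}

\begin{proof}
The first bound is \eqref{eq:KS}. It shows that $\psi$ has a limit as $r\to\infty$ which is independent of $\omega$ and $t$. We subtract this limit. For $1\le|I|\le k$ we have $|Z^I\psi|\lesssim\tau|\p\psi|_{k}\to0$ as $r\to\infty$. Integrating $\p_rZ^I\psi$ inward from infinity gives the second bound.
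\end{proof}

In the region
\[
\calV=\{t\ge2,\ r\ge t/2\}
\]
we have $r\approx\tau$. There we define
\[
X[\psi]=\p_q(r\psi)=r\p_q\psi+\tfrac12\psi,\qquad y[\psi]=-X[\p_t\psi].
\]
In $\calV$, the derivatives $\p_\tau\psi$ and $r^{-1}\nabla_\omega\psi$ are $O(\tau^{-1}|\psi|_1)$. Hence $\p_\alpha\psi=\ho_\alpha\p_q\psi+O(\tau^{-1}|\psi|_1)$. We apply this formula to $\psi$ and to its first derivatives, and use $\p_q\omega=0$, to obtain
\begin{align}
\p_\alpha\psi&=r^{-1}\ho_\alpha X[\psi]+O(\tau^{-1}|\psi|_1),\label{eq:d1}\\
\p_\alpha\p_\beta\psi&=\ho_\alpha\ho_\beta\p_q^2\psi+O(\tau^{-1}|\p\psi|_1).\label{eq:d2}
\end{align}
Comparing the two resulting expressions for $\p_t^2\psi$ gives
\begin{equation}\label{eq:d2y}
\p_\alpha\p_\beta\psi=r^{-1}\ho_\alpha\ho_\beta\,y[\psi]+O(\tau^{-1}|\p\psi|_1).
\end{equation}
Finally,
\begin{equation}\label{eq:box}
r\Box\psi=4\p_\tau X[\psi]+r^{-1}\Delta_\omega\psi .
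\end{equation}

\section{Building Block Expressions}\label{sec:blocks}

We begin with the background.

\begin{lem}\label{lem:background}
For $t\ge0$,
\begin{align*}
|\p\Pr|_9&\lesssim\tau^{-1},&|\Pr|_9&\lesssim(\jb q/\tau)^a,\\
|\p\Pf|_9&\lesssim\tau^{-1}\jb q^{-1/2},&|\Pf|_9&\lesssim\tau^{-1/2}.
\end{align*}
For $r\le t/2$ we also have $|\p\Pr|\lesssim\tau^{-1-a}$.
\end{lem}

\begin{proof}
Conservation of energy gives $\calE_{11}[\Pf]\lesssim1$, so the second line follows from Lemma \ref{lem:KS}.

We have $|F^{(l)}(q)|\lesssim\jb q^{1-l}$ for all $q$, and $|F^{(l)}(q)|\lesssim\jb q^{1-a-l}$ for $q\le1$. If $r\le\max(1,t/2)$, the second formula in \eqref{eq:rad} gives $|\p^\beta\Pr|\lesssim\tau^{-a-|\beta|}$. This proves all the claims in that region.

Now let $r\ge\max(1,t/2)$, and let $\mathcal A$ be the algebra of polynomials in $\omega$, $t/r$ and $1/r$. Its elements are bounded in this region. One checks that
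\[
\begin{gathered}
Z\mathcal A\subset\mathcal A,\qquad \p\mathcal A\subset r^{-1}\mathcal A,\qquad Z(r^{-1})\in r^{-1}\mathcal A,\\
Zq\in\mathcal A+q\mathcal A,\qquad Z(t+r)\in\mathcal A+(t+r)\mathcal A .
\end{gathered}
\]
So $Z^I\Pr$ is a sum of terms $r^{-1}b\,q^jF^{(l)}(q)$ and $r^{-1}b\,(t+r)^jF^{(l)}(-t-r)$, with $b\in\mathcal A$ and $j\le l$. Each term is $O(\jb q/\tau+\tau^{-a})$, and its gradient is $O(\tau^{-1})$.
\end{proof}

\begin{lem}[Radiation field]\label{lem:radiation}
We have $Y\approx\jb q^{-1-a}$ and $\int_\R Y(q,\omega)\,dq=A$. With $V(q,\omega)=\int_{-\infty}^qY(q',\omega)\,dq'$, we have in $\calV$
\begin{equation}\label{eq:radiation}
y[\Phi]=Y+O(\tau^{-1}\jb q^{-1/2}),\qquad X[\Phi]=V+O(\tau^{-1/2}).
\end{equation}
\end{lem}

\begin{proof}
Split $Y=Y_{\rm rad}+Y_{\rm fin}$ according to $\Phi=\Pr+\Pf$. By \eqref{eq:rad}, $X[\Pr]=F'(q)$ and $y[\Pr]=f(q)$. The tangential Laplacian of $\theta$ integrates to zero over a plane. Therefore
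\[
Y_{\rm rad}=-\frac1{4\pi}\int_{x\cdot\omega=q}\Delta\theta\,dS=-\frac12\int_{|q|}^\infty(r\theta)''\,dr=f(q).
\]

For $\Pf$, Lemma \ref{lem:background}, \eqref{eq:qgain} and \eqref{eq:box} give
\[
\begin{aligned}
|y[\Pf]|&\lesssim\jb q^{-3/2},&\qquad|\p_\tau y[\Pf]|&\lesssim\tau^{-2}\jb q^{-1/2},\\
|X[\Pf]|&\lesssim\jb q^{-1/2},&\qquad|\p_\tau X[\Pf]|&\lesssim\tau^{-3/2}.
\end{aligned}
\]
Thus $y[\Pf]$ and $X[\Pf]$ have continuous limits as $\tau\to\infty$, attained at the rates in \eqref{eq:radiation}.

We claim that the limit of $y[\Pf]$ is $Y_{\rm fin}$. For data in $C_c^\infty$ this is Friedlander's formula \cite[Section 6.2]{Hor}. It states that the radiation field of a free wave with data $(\psi_0,\psi_1)$ is $\frac1{4\pi}(R\psi_1-\p_qR\psi_0)$, where $R$ is the Radon transform, and that the limit may be differentiated. Both the limit of $y$ and the integral in \eqref{eq:Y} are bounded by $C\|(\psi_1,\nabla\psi_0)\|_{\calH^4}$. By Hardy's inequality, $C_c^\infty$ data are dense in this norm. The claim follows.

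Since $y=\p_qX-\p_\tau X$, the limit of $X[\Pf]$ is a primitive of $Y_{\rm fin}$. It vanishes at $q=\pm\infty$. This proves \eqref{eq:radiation} and $\int Y_{\rm fin}\,dq=0$. Finally, $Y=f+O(\jb q^{-3/2})$ is continuous and positive, and $a<\frac12$. Hence $Y\approx\jb q^{-1-a}$.
\end{proof}

Next we commute the equations. The symbol $\sum^{(k)}$ denotes a sum over $0\le j,l\le k$ with $j+l\le k+1$.

\begin{lem}\label{lem:commute}
Let $\phi$ solve \eqref{eq:wave}, with $|\p\phi|_4$ small. For $|I|\le k\le8$,
\begin{align}
|\Box_gZ^I\phi|&\lesssim\sum\nolimits^{(k)}|\p\phi|_j|\p\phi|_l,\label{eq:comphi}\\
|\Box_gZ^I\Theta|&\lesssim\frac\eps\tau|\p\Theta|_k+\frac{\eps^2}{\tau^2\jb q}+\sum\nolimits^{(k)}|\p\Theta|_j|\p\Theta|_l .\label{eq:comTheta}
\end{align}
For a single vector field,
\begin{equation}\label{eq:comone}
\Box_gZ\phi=-h^{\alpha\beta\gamma}\p_\gamma Z\phi\,\p_\alpha\p_\beta\phi+O\big(|\p\phi||\p\phi|_1|\p^2\phi|\big)+O\big(|\p\phi||\p^2\phi|\big).
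\end{equation}
The last term is absent when $Z=\p_t$.
\end{lem}

\begin{proof}
By the chain rule, $|h(\p\phi)|_j\lesssim|\p\phi|_j$ for $j\le8$, since at most one factor in each term carries more than four vector fields.

Apply $Z^I$ to $\Box\phi=-h^{\alpha\beta}\p_\alpha\p_\beta\phi$ and use the commutation relations. The term $h^{\alpha\beta}\p_\alpha\p_\beta Z^I\phi$ moves to the left side. The remaining terms are bounded by $|\p\phi|_j|\p^2\phi|_l$ with $j+l\le k$ and $l\le k-1$. Since $|\p^2\phi|_l\lesssim|\p\phi|_{l+1}$, this gives \eqref{eq:comphi}. For $|I|=1$, the same computation gives \eqref{eq:comone}. The last term there comes from $[\Box,Z]$ and $[\p,Z]$.

For \eqref{eq:Theta} the remaining terms are bounded by $|\p\phi|_j|\p\Theta|_{l+1}$, with $j,l$ as before, and by $\eps|\p\phi|_k|\p^2\Phi|_k$. By Lemma \ref{lem:background} and \eqref{eq:qgain},
\[
|\p\phi|_j\lesssim\eps\tau^{-1}+|\p\Theta|_j,\qquad|\p^2\Phi|_8\lesssim\tau^{-1}\jb q^{-1}.
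\]
This gives \eqref{eq:comTheta}.
\end{proof}

In $\calV$ we define the \emph{acoustic vector field}
\[
\calL=\p_\tau+H\p_q,\qquad H=\tfrac14h^{\alpha\beta}(\p\phi)\ho_\alpha\ho_\beta .
\]

\begin{lem}\label{lem:transport}
For any smooth $\psi$, in $\calV$,
\begin{equation}\label{eq:transport}
4\calL X[\psi]=r\Box_g\psi-r^{-1}\Delta_\omega\psi+O\big(|\p\phi||\p\psi|_1\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:d2}, $rh^{\alpha\beta}\p_\alpha\p_\beta\psi=4Hr\p_q^2\psi+O(|\p\phi||\p\psi|_1)$. Also $r\p_q^2\psi=\p_qX[\psi]-\p_q\psi$. Now add \eqref{eq:box}.
\end{proof}

\section{Bootstrap Assumption and Preliminary Bounds}\label{sec:boot}

\subsection{Bootstrap Assumption}

Set
\[
\sigma=\tfrac15\big(\tfrac12-a\big)\in\big(0,\tfrac1{10}\big).
\]
We use three parameters, chosen in the following order. First $T_0\ge2$ is large. Then $\delta\le1/T_0$ is small. Finally $0<\eps\le\delta^2$.

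\begin{defn}[Bootstrap Assumption]
The function $\phi=\eps\Phi+\Theta$ is a smooth solution of \eqref{eq:wave} on $[0,T_*]\times\R^3$, and
\begin{equation}\label{eq:boot}
\calE_8(t)\le\delta\eps(1+t)^\sigma\qquad\text{for }0\le t\le T_* .
\end{equation}
\end{defn}

This assumption is in force in Sections \ref{sec:boot}--\ref{sec:energy}, and all statements there refer to $t\le T_*$. Lemma \ref{lem:KS} gives
\begin{equation}\label{eq:preTheta}
|\p\Theta|_6\lesssim\delta\eps\tau^{\sigma-1}\jb q^{-1/2},\qquad|\Theta|_6\lesssim\delta\eps\tau^{\sigma-1/2}.
\end{equation}
Let $\chi=\phi-\eps\Pr=\eps\Pf+\Theta$. This function carries all the angular dependence of $\phi$. By Lemma \ref{lem:background}, \eqref{eq:qgain} and $\sigma+a<\frac12$,
\begin{gather}
|\p\chi|_6\lesssim\eps\tau^{\sigma-1}\jb q^{-1/2},\qquad|\chi|_6\lesssim\eps\tau^{\sigma-1/2},\label{eq:prechi}\\
|\p\phi|_6\lesssim\eps\tau^{\sigma-1},\qquad|\p^2\phi|_5\lesssim\eps\tau^{\sigma-1}\jb q^{-1},\qquad|\phi|_6\lesssim\eps(\jb q/\tau)^a .\label{eq:prephi}
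\end{gather}

\subsection{The Acoustic Flow}

Define the \emph{wave zone}
\[
\calW=\{t\ge T_0,\ r\ge t/2\}\subset\calV .
\]
Its past boundary is the part of $\calW$ where $t=T_0$ or $r=t/2$. Outside $\calW$, and on its past boundary, we have $\tau\lesssim T_0\jb q$. Since $\delta\le1/T_0$, \eqref{eq:preTheta} and Lemma \ref{lem:background} show that at all such points
\begin{equation}\label{eq:outside}
|\p\phi|_6\lesssim\eps\tau^{-1}.
\end{equation}

Since $|H|\lesssim\eps$, both $\calL t=\frac12(1-H)$ and $\calL(r-\frac t2)=\frac14(1+3H)$ are bounded below by a positive constant. So every point of $\calW$ is joined to the past boundary, within $\calW$, by an integral curve of $\calL$. We call these curves \emph{rays}. Along a ray $\omega$ is constant. We use $\tau$ as the parameter and write $'$ for $d/d\tau=\calL$. The initial point $(\tau_0,q_0,\omega)$ of a ray satisfies
\begin{equation}\label{eq:foot}
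\tau_0\ge T_0,\qquad\jb{q_0}\le\tau_0\lesssim T_0\jb{q_0}.
\end{equation}

\begin{lem}\label{lem:ray}
Let $\calR=\eps\tau^{-1}(\jb q/\tau)^a$. Along every ray,
\begin{equation}\label{eq:ray}
|q-q_0|\lesssim\eps\tau^\sigma,\qquad\jb{q_0}\lesssim\tau^\sigma\jb q,\qquad\int_{\tau_0}^\tau\calR\,d\tilde\tau\lesssim\eps .
\end{equation}
Moreover, for $|I|\le4$,
\begin{equation}\label{eq:Xeq}
X[Z^I\phi]'=\tfrac r4\,\Box_gZ^I\phi+O(\calR),\qquad|X[Z^I\phi](\tau_0)|\lesssim\eps .
\end{equation}
\end{lem}

\begin{proof}
We have $|q'|=|H|\lesssim\eps\tau^{\sigma-1}$, which gives the first two bounds. It also gives $\jb q\lesssim\tau_0+\tau^\sigma\lesssim\tau_0(\tau/\tau_0)^\sigma$. Hence $\calR\lesssim\eps\tau^{-1}(\tau/\tau_0)^{-a(1-\sigma)}$, and the third bound follows.

By \eqref{eq:prephi}, the last two terms of \eqref{eq:transport} with $\psi=Z^I\phi$ are $O(\calR+\eps^2\tau^{2\sigma-2})=O(\calR)$. The bound at $\tau_0$ follows from \eqref{eq:outside} and \eqref{eq:prephi}.
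\end{proof}

\section{Lagrangian Estimates I: Expansion of the Acoustic Flow}\label{sec:lag1}

Write $y=y[\phi]$, and let $y_0$ be its value at the initial point of a ray. Put
\[
\kappa=\frac{G(\omega)}{4r},\qquad\mu(\tau)=\exp\int_{\tau_0}^\tau\kappa y\,d\tilde\tau .
\]
By \eqref{eq:Gpos}, $\kappa\approx\tau^{-1}$ in $\calW$. To leading order, $\mu$ is the Jacobian of the acoustic flow.

\begin{prop}\label{prop:expand}
If $T_0$ is large enough, then along every ray
\begin{equation}\label{eq:expand}
y_0\approx\eps\jb{q_0}^{-1-a},\qquad\tfrac12y_0\le\mu y\le\tfrac32y_0,\qquad\mu\approx1+y_0\log(\tau/\tau_0).
\end{equation}
In particular, $\mu$ is increasing, and throughout $\calW$
\begin{equation}\label{eq:ybound}
0<y\lesssim\frac{\eps}{1+\eps\log\tau}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1} (Riccati equation). Insert \eqref{eq:d2y} into \eqref{eq:comone} with $Z=\p_t$. Since $\ho_0=-1$,
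\[
r\Box_g\p_t\phi=\frac{Gy^2}{r}+O\big(|\p\phi|_1|\p^2\phi|+\tau^{-1}|\p\phi|_1^2+\tau|\p\phi|_1^2|\p^2\phi|\big).
\]
By \eqref{eq:prephi}, the error is $O(\eps^2\tau^{3\sigma-2}\jb q^{-1})$. So is the last term of \eqref{eq:transport} for $\psi=\p_t\phi$.

For the angular term we use that $\Pr$ is radial. By \eqref{eq:prechi},
\[
r^{-1}|\Delta_\omega\p_t\phi|=r^{-1}|\Delta_\omega\p_t\chi|\lesssim\eps\tau^{\sigma-2}\jb q^{-1/2}.
\]
Recall that $X[\p_t\phi]=-y$. Thus \eqref{eq:transport} and \eqref{eq:ray} give
\begin{equation}\label{eq:riccati}
y'=-\kappa y^2+e,\qquad|e|\lesssim\eps\tau^{3\sigma-2}\jb q^{-1/2}\lesssim\eps\tau^{4\sigma-2}\jb{q_0}^{-1/2}.
\end{equation}

\textbf{Step 2} (Initial value). By \eqref{eq:preTheta} and \eqref{eq:qgain}, $|y[\Theta]|\lesssim\delta\eps\tau^\sigma\jb q^{-3/2}$. Hence Lemma \ref{lem:radiation} gives
\[
|y_0-\eps Y(q_0,\omega)|\lesssim\eps\tau_0^{-1}\jb{q_0}^{-1/2}+\delta\eps\tau_0^\sigma\jb{q_0}^{-3/2}
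\lesssim\eps T_0^{-\sigma}\jb{q_0}^{-1-a}.
\]
In the last step we used \eqref{eq:foot}, $\delta\le1/T_0$ and $a+5\sigma=\frac12$. Since $Y\approx\jb q^{-1-a}$, the first claim in \eqref{eq:expand} holds for large $T_0$.

\textbf{Step 3} (The corrector). Define $\calG=\mu y/y_0$. By \eqref{eq:riccati},
\begin{equation}\label{eq:linear}
\mu'=\kappa y_0\calG,\qquad\calG'=\frac{e}{y_0}\,\mu,\qquad\mu(\tau_0)=\calG(\tau_0)=1 .
\end{equation}
Suppose that $|\calG-1|\le\frac12$ on $[\tau_0,\tau_1]$. The first equation then gives $\mu\approx1+y_0\log(\tau/\tau_0)$ on this interval. The second equation gives
\[
\begin{aligned}
|\calG-1|&\lesssim\jb{q_0}^{1/2+a}\int_{\tau_0}^\infty\tau^{4\sigma-2}\big(1+\log(\tau/\tau_0)\big)\,d\tau\\
&\lesssim\jb{q_0}^{1/2+a}\tau_0^{4\sigma-1}\le\tau_0^{-\sigma}\le T_0^{-\sigma}.
\end{aligned}
\]
For large $T_0$ this implies $|\calG-1|\le\frac14$. By continuity, the bound holds along the whole ray. This proves \eqref{eq:expand}.

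It follows that $0<y\lesssim\big(\eps^{-1}\jb{q_0}+\log(\tau/\tau_0)\big)^{-1}$. By \eqref{eq:foot} and $T_0\le\eps^{-1}$, we have $\log\tau_0\lesssim\eps^{-1}\jb{q_0}$. This gives \eqref{eq:ybound}.
\end{proof}

\section{Lagrangian Estimates II: Pointwise Decay}\label{sec:lag2}

We first use the expansion to remove the loss $\tau^\sigma$ at the two lowest orders.

\begin{prop}\label{prop:sharp}
For $0\le t\le T_*$ we have $|\p\phi|_1\lesssim\eps\tau^{-1}$.
\end{prop}

\begin{proof}
By \eqref{eq:outside} it suffices to work in $\calW$. There \eqref{eq:d1} and \eqref{eq:prephi} give, for $k\le4$,
\begin{equation}\label{eq:XtoD}
\tau|\p\phi|_k\lesssim\eps+S_k,\qquad S_k:=\sum_{|I|\le k}|X[Z^I\phi]| .
\end{equation}
Since $\Box_g\phi=0$, Lemma \ref{lem:ray} gives $S_0\lesssim\eps$. Hence $|\p\phi|\lesssim\eps\tau^{-1}$.

Now let $X=X[Z\phi]$. By \eqref{eq:d1}, \eqref{eq:d2y} and \eqref{eq:prephi},
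\[
\p_\gamma Z\phi=r^{-1}\ho_\gamma X+O(\eps\tau^{-1}),\qquad
\p_\alpha\p_\beta\phi=r^{-1}\ho_\alpha\ho_\beta y+O(\eps\tau^{\sigma-2}),\qquad|X|\lesssim\eps\tau^\sigma .
\]
Insert these into \eqref{eq:comone}, and use $|\p\phi|\lesssim\eps\tau^{-1}$ and $y>0$. We obtain
\[
\tfrac r4\,\Box_gZ\phi=-\kappa yX+O(\eps\tau^{-1}y)+O(\eps^2\tau^{3\sigma-2}).
\]
The last term is $O(\calR)$, and $\tau^{-1}\lesssim\kappa$. Since $\mu'=\kappa y\mu$, equation \eqref{eq:Xeq} becomes
\[
|(\mu X)'|\lesssim\eps\mu'+\mu\calR .
\]
The function $\mu$ is increasing and $\mu(\tau_0)=1$. Integrating and dividing by $\mu(\tau)$, we find
\[
|X(\tau)|\lesssim|X(\tau_0)|+\eps+\int_{\tau_0}^\tau\calR\,d\tilde\tau\lesssim\eps .
\]
Thus $S_1\lesssim\eps$, and \eqref{eq:XtoD} completes the proof.
\end{proof}

At higher orders a loss of $\tau^{C\eps}$ is acceptable.

\begin{prop}\label{prop:higher}
For $0\le t\le T_*$ we have $|\p\phi|_4\lesssim\eps\tau^{C\eps-1}$.
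\end{prop}

\begin{proof}
Again it suffices to work in $\calW$. We prove $|\p\phi|_k\lesssim\eps\tau^{C_k\eps-1}$ by induction on $k\le4$. Proposition \ref{prop:sharp} is the case $k=1$, with $C_1=0$.

Let $2\le k\le4$. In each term of \eqref{eq:comphi}, either $\min(j,l)\le1$ or $j,l\le k-1$. Put $b=2C_{k-1}+1$. By \eqref{eq:XtoD} and the induction hypothesis, for $|I|\le k$,
\[
r|\Box_gZ^I\phi|\lesssim\eps\tau^{-1}S_k+\eps^2\tau^{b\eps-1}.
\]
Integrating \eqref{eq:Xeq} along a ray gives
\[
S_k(\tau)\lesssim\eps\tau^{b\eps}+\eps\int_{\tau_0}^\tau\tilde\tau^{-1}S_k\,d\tilde\tau .
\]
By Gr\"onwall's inequality, $S_k\lesssim\eps\tau^{C_k\eps}$ for some $C_k$. Now use \eqref{eq:XtoD}.
\end{proof}

\section{Energy Estimates: Main Energy Inequality}\label{sec:energy}

\begin{prop}\label{prop:energy}
For $0\le t\le T_*$,
\begin{equation}\label{eq:mainenergy}
\calE_8(t)\lesssim\big(\calE_8(0)+\eps^2\log(2+t)\big)(1+t)^{C\eps}.
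\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:background} and Propositions \ref{prop:sharp} and \ref{prop:higher},
\[
|\p h|+|\p\Theta|_1\lesssim\frac{\eps}{1+t},\qquad|\p\Theta|_4\lesssim\eps(1+t)^{C\eps-1}.
\]
Also $\|\tau^{-2}\jb q^{-1}\|_{L^2(\R^3)}\lesssim(1+t)^{-1}$.

Let $k\le8$, and consider a term $|\p\Theta|_j|\p\Theta|_l$ of \eqref{eq:comTheta} with $j\le l$. Then $j\le4$. If $j\le1$, its $L^2$ norm is $O(\eps(1+t)^{-1}\calE_k)$. If $j\ge2$, then $l\le k-1$, and its $L^2$ norm is $O(\eps(1+t)^{C\eps-1}\calE_{k-1})$. Set $\calE_{-1}=0$ and $B(t)=\calE_8(0)+\eps^2\log(2+t)$. Then \eqref{eq:energy} gives
\[
\calE_k(t)\lesssim B(t)+\eps\int_0^t\frac{\calE_k(s)}{1+s}\,ds+\eps\int_0^t(1+s)^{C\eps-1}\calE_{k-1}(s)\,ds .
\]
Suppose $\calE_{k-1}\lesssim B(t)(1+t)^{b\eps}$ for some $b\ge1$. Since $B$ is increasing, the last term is $O\big(B(t)(1+t)^{(b+C)\eps}\big)$. Gr\"onwall's inequality then gives a bound of the same form for $\calE_k$, with a larger $b$. Induction on $k$ proves \eqref{eq:mainenergy}.
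\end{proof}

\section{Local Existence and Uniqueness}\label{sec:local}

We record the standard local theory in the form that we need.

\begin{prop}\label{prop:local}
Let the data for $\Theta$ be smooth, and let $\eps$ and $\|\p\Theta(0)\|_{\calH^8}$ be small. Then \eqref{eq:Theta} has a unique smooth solution on a maximal interval $[0,T)$ on which $|\p\phi|$ stays below a fixed small constant. The function $\calE_8$ is finite and continuous on $[0,T)$, and
\begin{equation}\label{eq:initial}
\calE_8(0)\lesssim\|\p\Theta(0)\|_{\calH^8}+\eps^2 .
\end{equation}
If $T<\infty$, then either $\calE_8$ is unbounded on $[0,T)$, or $\sup|\p\phi|$ reaches that constant.
\end{prop}

\begin{proof}
The vector $\p\Theta$ solves a quasilinear symmetric hyperbolic system. By Lemma \ref{lem:background}, on bounded time intervals,
\[
|\p^\alpha\p\Phi|\lesssim\jb x^{-1-|\alpha|}\qquad(|\alpha|\le9).
\]
So the coefficients have bounded derivatives, and the source term $\eps h(\eps\p\Phi)\p^2\Phi$ belongs to $\calH^8$. Existence, uniqueness and continuation in $H^8$ are given by \cite{Kato}. Smoothness follows from finite speed of propagation and the propagation of local regularity.

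The energy estimates behind this theory also hold in $\calH^8$. Indeed, the weights $\jb x^{|\alpha|}$ have bounded logarithmic gradients, and products are estimated by putting the factor with fewer derivatives in $L^\infty$ with \eqref{eq:sob}. Time derivatives of $\p\Theta$ are recovered inductively from \eqref{eq:Theta}, with the same weights. On bounded time intervals, $Z^I$ is a combination of the $\p^\alpha$, $|\alpha|\le|I|$, with coefficients $O(\jb x^{|\alpha|})$. This gives the finiteness and continuity of $\calE_8$. At $t=0$ it gives \eqref{eq:initial}, where the source term contributes $O(\eps^2)$.
\end{proof}

\section{The Global Existence Theorem}\label{sec:global}

Let
\[
\Psi_\eps(\xi)=\min\{\max\{\xi,0\},\,\eps A\}.
\]

\begin{thm}[Main Theorem: The Precise Version]\label{thm:main}
Assume \eqref{eq:Gpos}, and let $(\Phi_0,\Phi_1)$ be expanding data with admissible profile $f$. There is $\delta_0>0$ with the following property. Let $0<\eps\le\delta_0$, and consider smooth data for \eqref{eq:wave} such that
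\begin{equation}\label{eq:data}
\big\|(\p_t\phi,\nabla\phi)|_{t=0}-\eps(\Phi_1,\nabla\Phi_0)\big\|_{\calH^8}\le\delta_0\eps .
\end{equation}
Then there is a unique smooth solution on $\R^{1+3}$. With $\tau=1+|t|+|x|$, it satisfies
\begin{equation}\label{eq:decay}
|\p\phi|\lesssim\frac\eps\tau,\qquad|\p^2\phi|\lesssim\frac{\eps}{\tau(1+\eps\log\tau)} .
\end{equation}
Finally, as $t\to+\infty$,
\begin{equation}\label{eq:fan}
\sup_{x\in\R^3}\Big|\,r\p_t\phi+\Psi_\eps\Big(\frac{2(r-t)}{G(\omega)\log t}\Big)\Big|=O\big((\log t)^{-a/2}\big).
\end{equation}
The constant in \eqref{eq:fan} may depend on $\eps$.
\end{thm}

Thus the limiting wave remembers only the number $\eps A$. For the Euler equations $G$ is constant, so the limit is spherically symmetric even though the solution is not. In the following corollary, $t$ is the original time variable.

\begin{cor}\label{cor:euler}
Consider \eqref{eq:RE} or \eqref{eq:CE} with $\Gamma>0$. Let $(\dot\rho,\dot w)$ be smooth, with $\nabla\times\dot w=0$. Assume \eqref{eq:expansion}, and assume that
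\[
\|(c\dot\rho/\varpi-\theta,\dot w)\|_{\calH^{11}}<\infty
\]
for the tail $\theta$ of some admissible profile. There is $\delta_1>0$ such that, for $0<\eps\le\delta_1$, all smooth irrotational data with
\[
\big\|(\rho-\bar\rho-\eps\dot\rho,\;w-\eps\dot w)|_{t=0}\big\|_{\calH^8}\le\delta_1\eps
\]
launch a smooth solution on $\R^{1+3}$. It satisfies $|\rho-\bar\rho|+|w|\lesssim\eps(1+|t|+|x|)^{-1}$, and as $t\to+\infty$,
\[
\sup_{x\in\R^3}\Big|\,|x|(\rho-\bar\rho)-\frac\varpi c\,\Psi_\eps\Big(\frac{c(|x|-ct)}{\Gamma\log t}\Big)\Big|\longrightarrow0 .
\]
\end{cor}

The hypotheses hold for $(\dot\rho,\dot w)=(\varpi\theta/c,0)$. They also hold if an arbitrary smooth irrotational pair in $\calH^{11}$ is added, provided $f$ is replaced by a large enough multiple of itself. This follows from the bound $|Y_{\rm fin}|\lesssim\jb q^{-3/2}$ in the proof of Lemma \ref{lem:radiation}.

\subsection{Proof of Global Existence and of \eqref{eq:decay}}

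Fix $T_0$ large enough for Proposition \ref{prop:expand} and for \eqref{eq:range} below. Let $\delta\le1/T_0$ be small, and put $\delta_0=\delta^2$.

By \eqref{eq:initial}, $\calE_8(0)\lesssim\delta^2\eps$. So \eqref{eq:boot} holds on some time interval. On any such interval, Proposition \ref{prop:energy} gives
\[
\calE_8(t)\le C\delta^2\eps\,\log(2+t)\,(1+t)^{C\delta^2}\le\tfrac12\delta\eps(1+t)^\sigma ,
\]
provided $\delta$ is small. By continuity, \eqref{eq:boot} holds on the whole maximal interval $[0,T)$. Since $|\p\phi|\lesssim\eps$ there, Proposition \ref{prop:local} gives $T=\infty$.

The first bound in \eqref{eq:decay} is Proposition \ref{prop:sharp}. In $\calW$, the second follows from \eqref{eq:d2y}, \eqref{eq:ybound} and Proposition \ref{prop:sharp}. Outside $\calW$ we have $|\p^2\phi|\lesssim\eps\tau^{-1}\jb q^{-1}$ by \eqref{eq:qgain}. There $\tau\lesssim T_0\jb q$, so $1+\eps\log\tau\lesssim\jb q$. This proves \eqref{eq:decay} for $t\ge0$.

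For negative times, consider $\tilde\phi(t,x)=-\phi(-t,x)$. It solves an equation of the form \eqref{eq:wave} with $\tilde G(\omega)=G(-\omega)>0$. Its background data are $(-\Phi_0,\Phi_1)$. By \eqref{eq:Y}, these have $\tilde Y(q,\omega)=Y(-q,-\omega)>0$, so they are expanding with the same profile. The argument above applies to $\tilde\phi$, after decreasing $\delta_0$ if necessary.

\subsection{Proof of \eqref{eq:fan}}

Let $X=X[\phi]$, and follow a ray.

\textbf{Step 1} (Range of $X$). Since $\Delta_\omega\phi=\Delta_\omega\chi$, \eqref{eq:transport} and \eqref{eq:prechi} give
\begin{equation}\label{eq:Xprime}
|X'|\lesssim\eps\tau^{\sigma-3/2}.
\end{equation}
By \eqref{eq:preTheta}, $|X[\Theta]|\lesssim\delta\eps\tau^\sigma\jb q^{-1/2}$. Together with Lemma \ref{lem:radiation} and \eqref{eq:foot}, this shows that along the whole ray
\[
X=\eps V(q_0,\omega)+O\big(\eps T_0^{-\sigma}\jb{q_0}^{-a}\big).
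\]
Since $Y\approx\jb q^{-1-a}$, we have $\min(V,A-V)\approx\jb q^{-a}$. So for large $T_0$,
\begin{equation}\label{eq:range}
0<X<\eps A,\qquad
X\lesssim\eps\jb{q_0}^{-a}\ \text{ if }q_0\le0,\qquad
\eps A-X\lesssim\eps\jb{q_0}^{-a}\ \text{ if }q_0\ge0 .
\end{equation}

\textbf{Step 2} (Position of the ray). By \eqref{eq:d1}, \eqref{eq:prephi} and $2r=\tau-1+q$,
\[
q'=H=\kappa X+O(\calR)=\frac{GX}{2\tau}+O(\calR).
\]
We integrate, using \eqref{eq:ray}. By \eqref{eq:Xprime}, we may replace $X$ by its value at the endpoint, at the cost of $O(\eps)$. Thus
\begin{equation}\label{eq:position}
q=q_0+\tfrac12GX\log(\tau/\tau_0)+O(\eps).
\end{equation}

\textbf{Step 3} (Comparison with the fan). In the rest of the proof, constants may depend on $T_0$ and $\eps$. Take a point of $\calW$ with $\ell=\log t$ large, and put $\xi=2q/(G\ell)$. By \eqref{eq:foot}, $\log\tau_0\le\log\jb{q_0}+O(1)$. If $q_0\le\ell^{1/2}$, then \eqref{eq:ray} gives $\tau\approx t$, so $\log\tau=\ell+O(1)$. There are three cases.
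\begin{itemize}
\item Suppose $|q_0|\le\ell^{1/2}$. Then \eqref{eq:position} gives $\xi=X+O(\ell^{-1/2})$. Since $\Psi_\eps$ is Lipschitz and $\Psi_\eps(X)=X$, we get $\Psi_\eps(\xi)=X+O(\ell^{-1/2})$.
\item Suppose $q_0>\ell^{1/2}$. Then $q_0$ dominates $\log\tau_0+O(1)$, and $\tau\ge t$. So \eqref{eq:position} gives $\xi\ge X$. Hence $X\le\Psi_\eps(\xi)\le\eps A$, while $\eps A-X=O(\ell^{-a/2})$ by \eqref{eq:range}.
\item Suppose $q_0<-\ell^{1/2}$. Then \eqref{eq:position} gives $\xi\le X$. Hence $0\le\Psi_\eps(\xi)\le X=O(\ell^{-a/2})$.
\end{itemize}
In every case, $|\Psi_\eps(\xi)-X|=O(\ell^{-a/2})$.

It remains to compare $X$ with $-r\p_t\phi$. By \eqref{eq:rad} and \eqref{eq:prechi}, in $\calW$,
\[
X+r\p_t\phi=\p_\tau(r\phi)=\eps F'(-t-r)+O(|\chi|_1)=O(\tau^{-a}).
\]
If $r\le t/2$, then $\Psi_\eps$ vanishes, and $r|\p_t\phi|=O(\tau^{-a})$ by Lemma \ref{lem:background} and \eqref{eq:prechi}. This proves \eqref{eq:fan} and completes the proof of Theorem \ref{thm:main}. \qed

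\subsection{Proof of Corollary \ref{cor:euler}}

Use $ct$ as the time variable. By \eqref{eq:G}, condition \eqref{eq:Gpos} holds. Choose $\Phi_0$ with $\nabla\Phi_0=\dot w$, and put $\Phi_1=-c\dot\rho/\varpi$. Then \eqref{eq:expansion} says exactly that $Y>0$, so $(\Phi_0,\Phi_1)$ is expanding.

Since $\nabla\times w=0$ initially, \eqref{eq:dictionary} defines data for $\phi$. We have $\theta^2\in\calH^8$, and multiplication by $\theta$ is bounded on $\calH^8$. Together with \eqref{eq:sob}, this shows that the quadratic term $Q$ in \eqref{eq:dictionary} has $\calH^8$ norm $O(\eps^2)$. So the left side of \eqref{eq:data} is $O(\delta_1\eps)$, and \eqref{eq:data} holds for small $\delta_1$.

The global solution of Theorem \ref{thm:main} defines a smooth solution of the Euler equations, as in Section \ref{sec:form}. The decay bound and the limit follow from \eqref{eq:decay}, \eqref{eq:fan}, \eqref{eq:dictionary} and \eqref{eq:G}. \qed

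\end{document}
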